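# Exact Matroid Intersection with Õ(nr^{2/3}) Independence Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aprile and Ronco recently computed the connected components of a matroid with a near-linear number of independence queries, without constructing its fundamental graph. We prove the directed analogue: reachability and strong components in the exchange graph of two matroids need only Õ(n) independence queries. This settles, up to logarithmic factors, the reachability problem of Blikstad, van den Brand, Mukhopadhyay and Nanongkai. We then solve matroid intersection exactly with Õ(nr^{2/3}) independence queries, improving the Õ(nr^{3/4}) bound of 2021. For the weighted problem, we improve Õ(nr log W) to Õ(nr^{2/3} log W) independence queries, and Õ(nr^{3/4} log W) to Õ(n√r log W) rank queries.

## 1. Introduction

Let $M_1,M_2$ be matroids on an $n$-element set $E$, and let $r$ be the largest size of a common independent set. *Matroid intersection* asks for a common independent set of size $r$. The weighted version asks for one of maximum weight, given integer weights of absolute value at most $W$, where $W\ge2$.

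We count oracle queries; all other computation is polynomial. The notation $\tilde O$ hides powers of $\log n$. Our randomized algorithms are Las Vegas: they are always correct, and their bounds hold in expectation.

| Problem | Oracle | Best previous bound | This paper |
|---|---|---|---|
| One augmenting path | independence | $\tilde O(n\sqrt r)$, Blikstad et al. [3] | $\tilde O(n)$ |
| Maximum cardinality | independence | $\tilde O(nr^{3/4})$, Blikstad [2] | $\tilde O(nr^{2/3})$ |
| Maximum weight | independence | $\tilde O(nr\log W)$, Ene–Nguyen [7] | $\tilde O(nr^{2/3}\log W)$ |
| Maximum weight | rank | $\tilde O(nr^{3/4}\log W)$, Tu [21] | $\tilde O(n\sqrt r\log W)$ |

The first three previous bounds are randomized. For small weights, the reduction of [13] also gives $\tilde O(nr^{3/4}W)$ independence queries or $\tilde O(n\sqrt r\,W)$ rank queries. Blikstad and Tu [4] identified the cost of one augmenting path as the remaining obstacle to beating $n^{7/4}$.

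**Theorem A.** Given a common independent set $S$, a Las Vegas algorithm with $\tilde O(n)$ independence queries finds the strong components of its exchange graph and all vertices reachable from a given set. It also enlarges $S$ or determines that $S$ is maximum.

**Theorem B.** There is a Las Vegas algorithm for maximum-weight matroid intersection with $\tilde O(nr^{2/3}\log W)$ independence queries. In particular, the unweighted problem needs $\tilde O(nr^{2/3})$ independence queries.

**Theorem C.** There is a deterministic algorithm for maximum-weight matroid intersection with $O(n\sqrt r\log^2 n\log(rW))$ rank queries.

Theorem A holds in the neighborhood-query model of [3]. There it is optimal up to logarithmic factors, since each query examines the neighborhood of only one vertex. It also improves Watanabe's $\tilde O(n\sqrt r)$ bound [22] for testing whether a maximum solution is unique, which he shows is equivalent to acyclicity of the exchange graph.

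Theorem B gives the first subquadratic independence-query bound for the weighted problem with polylogarithmic dependence on $W$. Theorem C matches the unweighted rank-query bound of [5] up to logarithmic factors.

### Ideas and credit

Binary search finds an exchange with $O(\log n)$ queries [5, 16]. Aprile and Ronco [1] search only among elements not yet known to be connected to the current one. Every successful search then merges two classes, and most of the graph is never examined.

We keep both ingredients: each search is charged to progress (Lemma 1), and classes known to be connected are traversed for free (Section 4). The new difficulty in a digraph is order. We can follow an arbitrarily long path cheaply if we process its vertices in the right order, but that order is unknown.

We learn the order by doubling. If a list with repetitions handles all walks with $2^i$ vertices, then two copies of it handle all walks with $2^{i+1}$ vertices. We use cheap searches along the doubled list to compress it back to almost its original size.

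The compression adapts the overlapping ball growing of Haeupler, Jiang and Saranurak [10] and Li [15], with a halving trick of Chang and Ghaffari [6]. Similar bootstrapping is used for parallel algorithms in [11]. Section 5 adapts DAG projections [12] and distance smoothing [17]. Section 6 uses the scaling framework of [9, 19, 21], with a batched auction in the style of [4, 14, 20]. We prove everything we need except for standard matroid facts.

## 2. Searching an implicit digraph

A *block* consists of known disjoint vertex sets $P,Q$ and a hidden set $N(f)\subseteq P$ for each $f\in Q$. Its arcs join each $f$ to the elements of $N(f)$. They are either all directed from $P$ to $Q$ or all from $Q$ to $P$. A *query* asks whether $N(f)$ meets a given set $X\subseteq P$.

The main example comes from a matroid base $B$. Take $P=B$ and $Q=E\setminus B$, and let $N(f)=\{e\in B:B-e+f\text{ is a base}\}$. Then $N(f)$ meets $X$ exactly when $(B\setminus X)+f$ is independent.

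An *oracle digraph* $G$ is a union of $O(1)$ blocks on a set $V$ of $n\ge2$ vertices. Its *core* is the union of the sets $P$, so every arc has an endpoint in the core.

Arc lengths $\ell$ are nonnegative and *separable*: within each block, $\ell(uv)=a(u)+b(v)$ for known functions $a,b$. Separability is preserved by reversing the graph, taking induced subgraphs, and replacing $\ell(uv)$ by $c\,\ell(uv)+c'+h(u)-h(v)$.

**Lemma 1 (relaxation).** Given $X,Y\subseteq V$ and $\lambda:X\to\mathbb R$, we can compute
$$\min\{\lambda(x)+\ell(xy):x\in X,\ xy\text{ an arc}\}$$
for all $y\in Y$, with minimizing arcs, using $O((|X|+|Y|)\log n)$ queries.

*Proof.* Treat each block separately, and sort its possible tails in $X$ by $\lambda+a$.

If the heads lie in $Q$, use binary search for each head $y$ to find the shortest prefix of tails that meets $N(y)$.

If the tails lie in $Q$, process them in sorted order. For a tail $x$, repeatedly use binary search to find an element of $N(x)$ among the heads in $Y$ not yet assigned, and assign it to $x$. Each search either assigns a head or finishes a tail. Each head is assigned to its best tail, if it has one. ∎

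A *schedule* $\sigma$ is a sequence containing every vertex at least once. A walk *fits* $\sigma$ if its vertex sequence is a subsequence of $\sigma$. Let $d_\sigma(u,v)$ be the least length of a $u$–$v$ walk that fits $\sigma$. All our schedules have polynomial length.

**Lemma 2 (scan).** Given $\lambda:V\to\mathbb R\cup\{\infty\}$, we can compute $\min_u(\lambda(u)+d_\sigma(u,v))$ for all $v$, with minimizing walks, using $\tilde O(|\sigma|)$ queries. The same holds with $d_\sigma(v,u)$ in place of $d_\sigma(u,v)$.

*Proof.* Give position $j$ the tentative value $\lambda(\sigma_j)$. Process an interval of positions recursively:

1. Process its left half.
2. Relax all arcs from the left half to the right half by Lemma 1, labeling each vertex by its least value in the left half.
3. Process its right half.

Every pair of positions $i<j$ is relaxed after the value at $i$ is final. So position $j$ ends with the best value of a fitting walk that ends there. Each recursion level costs $O(|\sigma|\log n)$ queries. For the last claim, reverse $G$ and $\sigma$. ∎

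## 3. A splitting lemma

Let $U$ be a nonempty set of at most $n$ vertices, with positive weights $\mu$ and a reflexive relation $\rho$. An *evaluation* computes the image $\rho(X)$ or the preimage $\rho^{-1}(X)$ of a set $X$. We write $\rho^i$ and $\rho^{-i}$ for the iterates.

A *chain* is a sequence $v_1,\dots,v_m$ with $(v_i,v_j)\in\rho$ for all $i\le j$. A list of sets $(U_1,\dots,U_s)$ *carries* a sequence if the sequence can be cut into $s$ consecutive, possibly empty pieces, with the $i$-th piece inside $U_i$.

**Lemma 3.** Let $t\ge1$ be an integer and $T=t\lceil\log_2n\rceil$. With $O(t\log^2n)$ expected evaluations, we can find subsets $U_1,C,U_2$ of $U$ such that:

- (a) $(U_1,C,U_2)$ carries every chain.
- (b) $\mu(U_1),\mu(U_2)\le\frac78\mu(U)$, and $\mu(U_1)+\mu(C)+\mu(U_2)\le(1+2/t)\mu(U)$.
- (c) Either $C=\emptyset$, or $C\subseteq\rho^{2T}(z)\cap\rho^{-2T}(z)$ for a known vertex $z$.

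We call $C$ a *cluster* and $z$ its *center*.

*Proof.* Normalize so that $\mu(U)=1$. We use two observations.

First, among any $t$ consecutive layers $\rho^{i+1}(X)\setminus\rho^i(X)$, one has weight at most $1/t$. Call such a layer *thin*. The same holds for $\rho^{-1}$.

Second, for any set $A$, the list $(U\setminus A,\rho(A))$ carries every chain: cut just before the first vertex in $A$. Symmetrically, $(\rho^{-1}(A),U\setminus A)$ carries every chain.

Sample $O(\log n)$ vertices independently from $\mu$, and compute $\rho^T(s)$ and $\rho^{-T}(s)$ for each sample $s$. Since $s\in\rho^T(v)$ exactly when $v\in\rho^{-T}(s)$, this gives empirical estimates of $\mu(\rho^T(v))$ and $\mu(\rho^{-T}(v))$ for all $v$. By Hoeffding's inequality and a union bound, with probability at least $1/2$ every estimate is within $1/16$ of its true value. Assume this for now.

*Case 1: some $z$ has both estimates at least $3/16$.* Both true values are at least $1/8$. Choose $A=\rho^i(z)$ and $B=\rho^{-j}(z)$, with $T\le i,j<T+t$, whose next layers are thin. Output
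$$U_1=U\setminus A,\qquad C=\rho(A)\cap\rho^{-1}(B),\qquad U_2=\rho(A)\setminus B.$$
Applying the second observation twice gives (a). For (b), we have $\mu(A),\mu(B)\ge1/8$, and
$$\mu(U_1)+\mu(\rho(A))\le1+1/t,\qquad \mu(C)+\mu(U_2)\le\mu(\rho(A))+1/t.$$
Property (c) follows from $T+t\le2T$.

*Case 2: every vertex has an estimate below $3/16$.* After reversing $\rho$ and the output list if necessary, the set $X_0$ of vertices with forward estimate below $3/16$ has weight at least $1/2$. Every $v\in X_0$ satisfies $\mu(\rho^T(v))<1/4$.

Maintain a set $X_i\subseteq X_0$ with $\mu(\rho^{it}(X_i))\ge1/4$.

- If $\mu(\rho^{(i+1)t}(X_i))\le1/2$, choose $A=\rho^j(X_i)$, with $it\le j<(i+1)t$, whose next layer is thin. Output $(U\setminus A,\emptyset,\rho(A))$, which satisfies (a)–(c).
- Otherwise, split $X_i$ into two halves by cardinality. One half, which we take as $X_{i+1}$, has $\mu(\rho^{(i+1)t}(X_{i+1}))\ge1/4$.

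This process cannot reach $i=\lceil\log_2n\rceil$. If it did, $X_i$ would be a single vertex $v\in X_0$ with $\mu(\rho^T(v))\ge1/4$.

An attempt uses $O(T\log n)$ evaluations. Any output satisfies (a) and (c), even if the estimates are wrong, and (b) can be checked directly. We restart if (b) fails or the halving runs out. The expected number of attempts is at most two. ∎

**Recursive splitting.** We will replace $U$ by $(U_1,C,U_2)$ and then split $U_1$ and $U_2$ in place in the same way. Clusters are never split, and empty sets are dropped.

We will always have $\mu(v)\ge1$ and $\mu(U)\le2n$, so the recursion has depth $O(\log n)$. Put $R=\lceil\log_2(2n^3)\rceil$. Fix $t=\Theta(\log^2n)$ large enough that the whole recursion increases the total weight of the list by a factor of at most
$$(1+2/t)^{O(\log n)}\le2^{1/R}.\tag{1}$$

## 4. Reachability with Õ(n) queries

Call an arc *tight* if its length is zero, and let $G_0$ be the subgraph of tight arcs. An unweighted graph is the case $\ell=0$.

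**Proposition 4.** With $\tilde O(n)$ expected queries, we can find the strong components of $G_0$. We can also find all vertices reachable in $G_0$ from a given set, together with paths to them.

*Proof.* Let $H$ be the graph of tight arcs found so far. A list $\Lambda=(C_1,\dots,C_s)$ of nonempty sets is *certified* if each $C_i$ lies within one strong component of $H$. Its size is $\|\Lambda\|=\sum_i|C_i|$.

Define a reflexive relation $\rho_\Lambda$ on $\bigcup_i C_i$ as follows. We have $(u,v)\in\rho_\Lambda$ if there are indices $i_1<\dots<i_k$, with $k\ge1$, such that $u\in C_{i_1}$, $v\in C_{i_k}$, and a tight arc leads from each of these sets to the next.

To evaluate $\rho_\Lambda(X)$, mark $C_j$ if it meets $X$ or receives a tight arc from a marked $C_i$ with $i<j$. Return the union of the marked sets. The marks are computed by the recursion of Lemma 2: process the left half of the list, apply Lemma 1 with zero labels from its marked sets to the right half, and process the right half. This costs $\tilde O(\|\Lambda\|)$ queries.

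Add the tight arcs found to $H$. If $\Lambda$ is certified, every vertex of $\rho_\Lambda(X)$ is then reachable from $X$ in $H$. Preimages are handled symmetrically.

For $i=0,\dots,R$, we construct a certified list $\Lambda_i$ such that

- $\Lambda_i$ carries every walk of $G_0$ with at most $2^i$ vertices, counted with repetition, and
- $\|\Lambda_i\|\le2^{i/R}n$.

Let $\Lambda_0$ list all singletons.

Given $\Lambda_i$, let $\mu(v)\ge1$ be the number of its sets that contain $v$. For $U\subseteq V$, concatenate two copies of $\Lambda_i$, intersect every set with $U$, and drop the empty sets. This certified list has size $2\mu(U)$. Let $\rho_U$ be its relation.

The list carries every walk of $G_0[U]$ with at most $2^{i+1}$ vertices. Hence every such walk is a chain of $\rho_U$.

Split $V$ recursively, using $\rho_U$ to split $U$, until only clusters remain. Let $\Lambda_{i+1}$ be the resulting list. We check its properties.

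- By Lemma 3(a), applied at each split, it carries all walks with at most $2^{i+1}$ vertices.
- Each cluster lies in an iterated image and an iterated preimage of its center, both of which were computed by evaluations. So it lies in its center's strong component of $H$.
- By (1), its size is at most $\sum_C\mu(C)\le2^{1/R}\mu(V)=2^{1/R}\|\Lambda_i\|$.

Splitting $U$ costs $\tilde O(\mu(U))$ expected queries. The sets at each recursion depth have total weight at most $2n$. Thus all $R$ rounds together cost $\tilde O(n)$.

The final list carries every simple path. One evaluation of $\rho_{\Lambda_R}(X)$ therefore returns exactly the vertices reachable from $X$, and leaves paths to them in $H$.

Finally, a nontrivial strong component of $G_0$ has a closed walk with at most $n^2$ arcs that visits all its vertices. The list $\Lambda_R$ carries $2n$ laps of this walk. It has at most $2n$ sets, so some lap lies within a single set. Hence $G_0$ and $H$ have the same strong components. ∎

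A tight path is *chordless* if no tight arc jumps forward over one of its vertices.

**Lemma 5.** A tight simple path $v_0,\dots,v_m$ can be made chordless, with the same endpoints, using $O(n\log n)$ queries, provided the lengths are integers.

*Proof.* Apply Lemma 1 with lengths $n\ell$ and labels $\lambda(v_i)=i$. For each $j\ge1$, this finds the earliest $v_i$ with a tight arc to $v_j$. Follow these arcs backwards from $v_m$ to $v_0$. ∎

**Proof of Theorem A.** The exchange graph of $S$ has two terminals $\mathsf s,\mathsf t$. For $e\in S$ and $f\notin S$, its arcs are:

- $e\to f$ if $S-e+f$ is independent in $M_1$, and $f\to e$ if it is independent in $M_2$;
- $\mathsf s\to f$ if $S+f$ is independent in $M_1$, and $f\to\mathsf t$ if it is independent in $M_2$.

These are four blocks with $Q=E\setminus S$. Each block query is one independence query, of the form $(S\setminus X)+f$ or $S+f$.

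It is standard that $S$ is maximum exactly when there is no $\mathsf s$–$\mathsf t$ path, and that exchanging along a chordless such path enlarges $S$ [3, Section 2]. Apply Proposition 4 and Lemma 5 with $\ell=0$. ∎

## 5. Distances

In this section the core has $\kappa\ge1$ vertices, $k$ is any fixed positive integer, and $d$ denotes distance.

**Lemma 6.** Suppose the lengths are positive integers. Let $I=O(\log n)$ be a positive integer, and let $0<\varepsilon\le1$ with $1/\varepsilon=O(\log n)$. With $\tilde O(n\kappa^{2/k})$ expected queries, we can find a schedule $\sigma$ of length $\tilde O(n\kappa^{1/k})$ such that
$$d_\sigma(u,v)\le(1+\varepsilon)d(u,v)\quad\text{whenever }d(u,v)\le2^I.$$

*Proof.* Give core vertices weight $\mu(v)=n/\kappa$ and other vertices weight $1$, so that $\mu(V)\le2n$. Put $\beta=(4\kappa)^{1/k}$ and $\gamma=\varepsilon/(2I)$. Then $(1+\gamma)^I\le1+\varepsilon\le2$.

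We use the following *cutting fact*. For an integer $m\ge1$ and $\delta>0$, a path of length at most $m\delta$ can be cut, by deleting arcs, into at most $m$ pieces of length at most $\delta$. To see this, take maximal pieces greedily.

Write $d_U$ for distance in $G[U]$. A schedule $\sigma$ of $G[U]$ is *$i$-good* if, for every $0\le j\le i$,
$$d_\sigma(u,v)\le(1+\gamma)^jd_U(u,v)\quad\text{whenever }d_U(u,v)\le2^j.$$

We describe a procedure $\mathrm{Build}(U)$ that returns an $I$-good schedule. If $U$ has no core vertex, then $G[U]$ has no arcs, and we return any ordering of $U$. Otherwise let $\sigma_0$ be two copies of an ordering of $U$, which is $0$-good. We construct $\sigma_1,\dots,\sigma_I$ and return $\sigma_I$.

*Constructing $\sigma_{i+1}$.* Let $\tau$ be three copies of the $i$-good schedule $\sigma_i$. The cutting fact gives
$$d_\tau(u,v)\le(1+\gamma)^id_U(u,v)\quad\text{whenever }d_U(u,v)\le3\cdot2^i.\tag{2}$$
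With $T$ as in Section 3, put $\delta=\gamma2^i/(8T)$ and
$$\rho=\{(u,v):d_\tau(u,v)\le2\delta\}.$$
By (2), every path in $G[U]$ of length at most $\delta$ is a chain. One scan of $\tau$ evaluates $\rho$, or its restriction to any subset.

Split $U$ recursively using these restrictions, stopping at sets of weight at most $\mu(U)/\beta$. The final list consists of clusters and small sets $U_1,\dots,U_s$. By (1), its total weight is at most $2\mu(U)$. At most $2\beta$ sets are split at each depth, so there are $\tilde O(\beta)$ splits. By Lemma 3(c), each cluster vertex has distance at most $2T\cdot2\delta=\gamma2^i/2$ both to and from its center.

For each center $z$, scan $\tau$ backwards and forwards from $z$, and consider the explicit graph formed by the returned walks. Let $\pi_z$ list $U$ by decreasing distance to $z$ in this graph, and then again by increasing distance from $z$. Lengths are positive, so shortest paths of this graph to and from $z$ fit the respective halves. Therefore
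$$d_{\pi_z}(u,v)\le d_\tau(u,z)+d_\tau(z,v).\tag{3}$$

Let $\pi$ be the concatenation of $\mathrm{Build}(U_1),\dots,\mathrm{Build}(U_s)$ in list order, and let $m=\lceil2^{i+1}/\delta\rceil=\tilde O(1)$. Define $\sigma_{i+1}$ to be $\sigma_i$, followed by all the $\pi_z$, followed by $m$ copies of $\pi$.

*Correctness.* It suffices to consider a shortest $u$–$v$ path in $G[U]$ whose length $\Delta$ lies in $(2^i,2^{i+1}]$.

If the path meets a cluster with center $z$, then
$$d_U(u,z)+d_U(z,v)\le\Delta+\gamma2^i\le\min\{(1+\gamma)\Delta,\ 3\cdot2^i\}.$$
By (2) and (3), $d_{\pi_z}(u,v)\le(1+\gamma)^{i+1}\Delta$.

Otherwise, cut the path into at most $m$ chains. Each avoids all clusters, so it is carried by $(U_1,\dots,U_s)$. A piece assigned to $U_j$ is a shortest path of $G[U_j]$ of length at most $2^{i+1}$. Replace it by a walk with the same endpoints that fits $\mathrm{Build}(U_j)$ and is at most $(1+\gamma)^{i+1}$ times as long. The resulting $u$–$v$ walk fits $m$ copies of $\pi$. So $\sigma_{i+1}$ is $(i+1)$-good.

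*Cost.* After $k$ levels of recursive calls to Build, a set has weight at most $2n/\beta^k<n/\kappa$, and hence has no core vertex. For calls with at most $j$ further levels, let $s_j$ and $c_j$ bound the schedule length and the expected query cost per unit of weight. Then $s_0=1$, $c_0=0$, and
$$s_j=\tilde O(\beta+s_{j-1}),\qquad c_j=\tilde O(\beta s_j+c_{j-1}).$$
Since $k$ is fixed, $s_k=\tilde O(\beta)$ and $c_k=\tilde O(\beta^2)$. ∎

**Proposition 7.** Suppose the lengths are nonnegative integers. Given $A\subseteq V$ and a positive integer $D\le n^{O(1)}$, we can compute $\min\{D,d(A,v)\}$ for all $v$ with $\tilde O(n\kappa^{2/k})$ expected queries.

*Proof.* A *potential* is a function $h:V\to\mathbb Z_{\ge0}$ that vanishes on $A$ and satisfies $h(v)-h(u)\le\ell(uv)$ on every arc. We first find a potential with
$$h(v)\ge\lfloor\min\{D,d(A,v)\}/2\rfloor.\tag{4}$$

Add $1/(2n)$ to every length, and call the new distance $d'$. Put $I=\lceil\log_2(2nD)\rceil$ and $\varepsilon=1/(4I)$. Apply Lemma 6 to the lengths $2n\ell+1$. After rescaling, it gives a schedule with $d'\le d'_\sigma\le(1+\varepsilon)d'$ on pairs with $d'\le D$.

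Let $\alpha_j=1+j/I$. Set $\varphi_0=0$ on $A$ and $\varphi_0=D$ elsewhere. For $0\le j<I$, compute by one scan
$$\varphi_{j+1}(v)=\min_u\big(\varphi_j(u)+\alpha_{j+1}d'_\sigma(u,v)\big).$$
Each $\varphi_j$ vanishes on $A$ and satisfies $\min\{D,d(A,v)\}\le\varphi_j(v)\le D$. We claim that, for all $u,v$,
$$\varphi_j(v)-\varphi_j(u)\le\alpha_jd'(u,v)+D2^{-j}.\tag{5}$$

This is clear for $j=0$. Assume it for $j$, and define
$$\psi(v)=\min_u\big(\varphi_j(u)+\alpha_{j+1}d'(u,v)\big).$$
A minimizer $u$ satisfies $\alpha_{j+1}d'(u,v)\le\varphi_j(v)-\varphi_j(u)$. Hence $d'(u,v)\le D$, and (5) also gives $d'(u,v)\le ID2^{-j}$. Therefore
$$\psi(v)\le\varphi_{j+1}(v)\le\psi(v)+2\varepsilon ID2^{-j}=\psi(v)+D2^{-j-1}.$$
The triangle inequality gives $\psi(v)-\psi(u)\le\alpha_{j+1}d'(u,v)$ for all $u,v$. This proves (5) for $j+1$.

Put $g=\varphi_I/2$. By (5), $g(v)-g(u)<\ell(uv)+1/n$ on every arc. The $n$ fractional parts of $g$ leave a gap of length at least $1/n$ on the unit circle. So we can choose $\theta\in[0,1)$ such that every $g(v)+\theta$ has fractional part at most $1-1/n$.

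Set $h=\lfloor g+\theta\rfloor$. On every arc, $h(v)<h(u)+\ell(uv)+1$. Thus $h$ is a potential, and it satisfies (4).

Now replace $\ell(uv)$ by $\ell(uv)+h(u)-h(v)$ and repeat. Let $\bar h$ be the sum of the potentials found so far. It is a potential for the original lengths, and the current distance from $A$ to $v$ is $d(A,v)-\bar h(v)$. By (4), each repetition reduces a positive deficit $\min\{D,d(A,v)\}-\bar h(v)$ to at most half its value, rounded up. After $\lceil\log_2D\rceil$ repetitions, all deficits are at most $1$.

Finally, use Proposition 4 to find the vertices reachable from $A$ by currently tight arcs. Their deficits are already nonpositive. Add $1$ to $\bar h$ on all other vertices. The result is still a potential, so
$$\min\{D,d(A,v)\}\le\bar h(v)\le d(A,v).$$
Return $\min\{D,\bar h\}$. ∎

## 6. Matroid intersection: proof of Theorem B

### 6.1 Matroid facts

Let $M$ be a matroid and $p$ an integer weight vector. Write $p(X)=\sum_{e\in X}p(e)$. We use the following standard facts; see [18, Chapters 39–41] and [7, Section 2].

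- **(F1)** A base $B$ is $p$-maximum exactly when $p(e)\ge p(f)$ for every exchange $B-e+f$ that is a base.
- **(F2)** The $p$-maximum bases are the bases of a matroid $M^p$. Let $B$ be one of them, let $X$ be independent in $M^p$, and let $f\notin X$. Then $X+f$ is independent in $M^p$ exactly when $\{e\in B:p(e)>p(f)\}\cup\{e\in X+f:p(e)=p(f)\}$ is independent in $M$. So a greedy pass in $M^p$ costs $O(n)$ queries.
- **(F3)** A base of $M^p$ with the largest possible intersection with a set $X$ is $(p+\mathbf 1_X)$-maximum in $M$. This follows directly from (F1) and integrality.
- **(F4)** Let $B$ be a base, $X\subseteq B$ and $Y\subseteq E\setminus B$. If the pairs $(e,f)\in X\times Y$ for which $B-e+f$ is a base contain a unique perfect matching, then $(B\setminus X)\cup Y$ is a base.

### 6.2 Scaling

Delete the elements of negative weight. A greedy maximal common independent set gives a number $\bar r\in[r,2r]$, and we may assume $\bar r>0$. Add $\bar r$ free dummy elements of weight zero to both matroids, and truncate both to rank $\bar r$.

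The dummies form a common base, and every original common independent set extends to a common base of the same weight. So it suffices to find a maximum-weight common base. The parameters have grown by constant factors, and we again call them $n$ and $r$.

A *state* for an integer vector $w$ consists of integer vectors $p,q$, a $p$-maximum base $B_1$ of $M_1$, and a $q$-maximum base $B_2$ of $M_2$, with
$$w\le p+q\le w+1.$$
Its *sources* are the elements of $B_1\setminus B_2$, and its *sinks* are those of $B_2\setminus B_1$. The state is *complete* if $B_1=B_2$. In that case, every common base $B$ satisfies
$$w(B)\le(p+q)(B)\le(p+q)(B_1)\le w(B_1)+r.$$
Thus a complete state for $r+1$ times the input weights gives an optimal solution.

We reveal these multiplied weights one bit at a time, in $O(\log(rW))$ *scales*. Initially $w=p=q=0$, and both bases are the dummy base.

A scale starts from a complete state $(p',q',S,S)$ for $w'$, and new weights $w$ with $w-2w'\in\{0,1\}^E$. Initialize $p$ and $q$ to
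$$p_0=2p',\qquad q_0=w-p_0,$$
and find maximum bases greedily. Since $q_0\le2q'+1$, all bases $B_1$ of $M_1$ and $B_2$ of $M_2$ satisfy
$$p_0(B_1)+q_0(B_2)\le2p'(S)+2q'(S)+r\le w(S)+3r.\tag{6}$$

Call $x=p_0-p$ the *price* vector. During the scale we maintain the invariant
$$x\ge0,\quad\text{and}\quad q=q_0\text{ on all sinks.}\tag{7}$$

**Lemma 8.** In a state satisfying (7), the total price of the sources is at most $4r$.

*Proof.* We have $p(B_1)+q(B_2)\ge(p+q)(S)\ge w(S)$. Together with (6), this gives
$$x(B_1)\le(q-q_0)(B_2)+3r.$$
Now $q-q_0\le x+1$ everywhere, and $q-q_0=0$ on sinks. So the right side is at most $x(B_1\cap B_2)+4r$. ∎

### 6.3 An auction

**Lemma 9.** For any integer $L\ge1$, we can turn the initial state of a scale into a state satisfying (7) with at most $5r/L$ sources, using $O(nL^2)$ independence queries.

*Proof.* We maintain $x\le L$ and repeat the following round.

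1. Let $F=B_2\cup\{e:x(e)=L\}$. Extend $B_1\cap F$ to a maximal $M_1^p$-independent subset $J$ of $F$.
2. If $r-|J|\le r/L$, replace $B_1$ by a base of $M_1^p$ containing $J$, and stop.
3. Greedily choose a maximal $Y\subseteq E\setminus F$ such that $p+q=w$ on $Y$, the set $J\cup Y$ is independent in $M_1^p$, and $Y$ is independent in $M_2^q$.
4. Let $Z$ be the set of elements not spanned by $J\cup Y$ in $M_1^p$. Let $Z_0=\{e\in Z:p(e)+q(e)=w(e)\}$.
5. Replace $B_1$ by a base of $M_1^p$ containing $J\cup Y$. Replace $B_2$ by a base of $M_2^q$ that contains $Y$ and lies in $B_2\cup Y$.
6. Set $p\leftarrow p-\mathbf 1_Z$ and $q\leftarrow q+\mathbf 1_{Y\cup Z_0}$.

By (F2), a round costs $O(n)$ queries.

*The result is a state.* The set $Z$ is disjoint from $F\cup Y$. So the bounds $0\le x\le L$ and $w\le p+q\le w+1$ persist.

The new $B_1$ meets $E\setminus Z$ in exactly $J\cup Y$, which is the largest intersection possible in $M_1^p$. By maximality, $Y$ spans $Z_0$ in $M_2^q$. So the new $B_2$ meets $Y\cup Z_0$ in exactly $Y$, again the largest intersection possible. By (F3), both bases are maximum after step 6. Here we use that $p-\mathbf 1_Z$ and $p+\mathbf 1_{E\setminus Z}$ have the same maximum bases.

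*The invariant persists.* The old $B_1\cap B_2$ lies in $J$, and all elements added to $B_2$ lie in the new $B_1$. So neither step 2 nor step 5 creates a sink. Sinks lie in $F$, where $q$ is unchanged.

*Number of rounds.* Each full round increases $q(B_2)-p(B_1)$ by
$$|Y|+(r-|J|-|Y|)>r/L.$$
The bases are always maximum, $p\ge p_0-L$, and $q\le q_0+L+1$. So the total increase is at most $(2L+1)r$, and there are $O(L^2)$ rounds.

*Number of sources.* At termination, at most $r/L$ sources lie outside $J$. Those in $J$ have price $L$, so by Lemma 8 there are at most $4r/L$ of them. ∎

### 6.4 Removing the remaining sources

The *exchange graph of a state* has vertex set $E$ and two blocks:

- an arc $e\to f$ of length $p(e)-p(f)$ for each exchange $B_1-e+f$ that is a base of $M_1$;
- an arc $f\to e$ of length $q(e)-q(f)$ for each exchange $B_2-e+f$ that is a base of $M_2$.

The lengths are separable, and they are nonnegative by (F1). The core $B_1\cup B_2$ has at most $2r$ vertices. Let $A\ne\emptyset$ be the set of sources, and let $\Delta$ be its distance to the sinks. We use two operations.

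**Dual step of size $s$.** For an integer $0\le s\le\Delta$, put $y(v)=\max\{0,s-d(A,v)\}$. Set $p\leftarrow p-y$ and $q\leftarrow q+y$.

The length of an arc $uv$ becomes $\ell(uv)-y(u)+y(v)\ge0$, so by (F1) we still have a state. Sinks are unaffected, so (7) persists. The price of every source rises by $s$. Lemma 8 therefore implies $\Delta\le4r$; in particular, $\Delta$ is finite.

A step of size $1$ requires only the set reachable from $A$ by tight arcs. A step of size $\Delta$ makes every shortest path from $A$ to the sinks tight.

**Augmentation.** Given a tight path from a source to a sink, make it chordless by Lemma 5, and perform all the exchanges on it.

The path's arcs from the first block are vertex-disjoint. Write them in path order as $e_1f_1,\dots,e_mf_m$. There is no tight arc $e_if_j$ with $i<j$, so they form the unique perfect matching of tight exchanges between their tails and heads. By (F4) applied to $M_1^p$, the new $B_1$ is a $p$-maximum base. The same argument applies to $B_2$.

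Each arc $uv$ of the path changes $\mathbf 1_{B_1}-\mathbf 1_{B_2}$ by $\mathbf 1_v-\mathbf 1_u$. These changes telescope. So one source and one sink disappear, no new ones are created, and (7) persists.

**One scale.** Put $L=\lceil r^{1/3}\rceil$.

1. Run Lemma 9.
2. While there are more than $L$ sources, apply Proposition 4 from the sources. If a sink is reachable by tight arcs, augment. Otherwise take a dual step of size $1$.
3. While a source remains, apply Proposition 7 with $k=6$ and $D=4r$. Take a dual step of size $\Delta$, find a tight source–sink path by Proposition 4, and augment.

Stage 1 costs $O(nr^{2/3})$ queries.

Stage 2 makes at most $5r/L$ augmentations. Just after its last dual step there are more than $L$ sources, and each was a source during all of its dual steps. By Lemma 8, it therefore makes at most $4r/L$ dual steps. Its cost is $\tilde O(nr/L)=\tilde O(nr^{2/3})$.

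Stage 3 has at most $L$ iterations, each costing $\tilde O(nr^{1/3})$.

Thus a scale reaches a complete state with $\tilde O(nr^{2/3})$ expected queries. Summing over the $O(\log(rW))$ scales proves Theorem B. Unit weights give the unweighted case. ∎

## 7. Rank queries: proof of Theorem C

Rank queries let us search a block from both sides. For a base $B$, an element $e\in B$ can be exchanged with some element of $Y\subseteq E\setminus B$ exactly when $(B-e)\cup Y$ has rank $r$. Since lengths are separable, binary search with $O(\log n)$ queries finds the cheapest arc from a vertex into a set, or from a labeled set into a vertex.

The next lemma uses the logarithmic method, in the spirit of Eppstein's dynamic closest-pair structure [8].

**Lemma 10.** Shortest paths from the sources in the exchange graph of a state can be computed deterministically with $O(n\log^2n)$ rank queries.

*Proof.* Run Dijkstra's algorithm, writing $d(u)$ for the distance of a settled vertex $u$. Partition the settled vertices into groups whose sizes are distinct powers of two. Merge and rebuild groups as in a binary counter.

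When a group $X$ is built, each $u\in X$ in turn *claims* its nearest out-neighbor among the unsettled vertices not yet claimed in this group, if there is one. When $v$ is claimed, compute its *value* $\min_{u'\in X}(d(u')+\ell(u'v))$ and a minimizing arc. When a vertex is settled, its claimant in each group makes a new claim.

Consider an arc $uv$ with $u\in X$ and $v$ unsettled. If $v$ is claimed in $X$, its value is at most $d(u)+\ell(uv)$. Otherwise, $v$ was available when $u$ last chose, so the vertex claimed by $u$ has value at most $d(u)+\ell(uv)$. Hence an unsettled claimed vertex of least value, over all groups, is a correct next vertex for Dijkstra's algorithm.

Each vertex takes part in $O(\log n)$ group constructions. Each settling causes at most one new claim per group. So there are $O(n\log n)$ attempted claims, each costing $O(\log n)$ queries. ∎

We use the scales of Section 6 with $L=\lceil\sqrt r\rceil$, and replace Lemma 9 by the one-element auction of [19, 21]. While some source $e$ has $x(e)<L$, do the following.

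- If $p(e)+q(e)=w(e)$, insert $e$ into $B_2$ by a tight exchange if one exists. Then increase $q(e)$ by one.
- Otherwise, remove $e$ from $B_1$ by a tight exchange if one exists. Then decrease $p(e)$ by one.

By (F3), with $X=\{e\}$ or $X=E-e$, each step yields a state. No sink is created, and $q$ is unchanged on sinks, so (7) persists. The two cases alternate for each element, so there are at most $2nL$ steps. Each costs $O(\log n)$ rank queries.

Afterwards every source has price $L$, so Lemma 8 leaves at most $4r/L$ sources. Remove each one using Lemma 10, a dual step of size $\Delta$, and an augmentation along the shortest path found.

A scale therefore costs $O(n\sqrt r\log^2n)$ rank queries, and every step is deterministic. This proves Theorem C. ∎

## 8. What remains open

We have not optimized the logarithmic factors. Randomness enters only through the sampling in Lemma 3, but we do not know how to remove it, so the deterministic bound of $\tilde O(nr^{5/6})$ independence queries [2] is not improved. It also remains open whether $\tilde O(n\sqrt r)$ independence queries suffice for matroid intersection.
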